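\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\T{{\mathbb T}}
\def\Q{{\mathbb Q}}
\def\e{{\mathrm e}}
\def\re{\operatorname{Re}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{remark}{Remark}[section]

\begin{document}
\title[Exact threshold and almost sure cascades]{The exact threshold for unbounded Sobolev trajectories and almost sure cascades for the cubic Szeg\H{o} and wave guide Schr\"odinger equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The cubic Szeg\H{o} equation is the resonant system of the half wave equation on $\T$ and of the wave guide equation $(i\partial_t+\partial_{xx}-|D_y|)U=|U|^2U$ on $\R\times\T$. Its unbounded trajectories have so far been obtained by Baire's theorem. We determine which trajectories are unbounded. Assuming that the conserved singular values are simple, we define from them an explicit exponent $s_c\in[\frac12,\infty]$. The trajectory is bounded in $H^s$ for $s<s_c$ and, if its frequencies are rationally independent, it is unbounded for $s>s_c$. We also compute the supremum in time of the gradient exactly. We deduce that Gaussian data, which may be smooth, are almost surely unbounded in $H^s$ for every $s>\frac12$, as soon as their variances decay more slowly than any $\e^{-c\sqrt n}$. The threshold and the almost sure cascade pass to the wave guide equation through its modified wave operator. The proofs rest on an expansion of the solution in Blaschke products.
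\end{abstract}

\maketitle

\section{Introduction}
We study the transfer of energy to high frequencies for the wave guide Schr\"odinger equation
\begin{equation}\label{WS}
(i\partial_t+\mathcal A)U=|U|^2U,\qquad \mathcal A:=\partial_{xx}-|D_y|,\quad (x,y)\in\R\times\T,
\end{equation}
for the half wave equation
\begin{equation}\label{HW}
i\partial_tw-|D_y|w=|w|^2w,\qquad y\in\T,
\end{equation}
and above all for their common resonant system, the cubic Szeg\H{o} equation
\begin{equation}\label{Sz}
i\partial_tu=\Pi_+(|u|^2u),\qquad y\in\T.
\end{equation}
Here $\Pi_+$ is the projector onto the non-negative Fourier modes, and we write $H^s_+:=\Pi_+H^s(\T)$. For the three equations, the conservation laws control half a derivative in $y$, and some solutions are known to be unbounded in $H^s_y$ for $s>\frac12$. We address two further questions. Given a datum and an exponent $s$, is the trajectory bounded in $H^s$? And does a datum chosen at random have an unbounded trajectory?

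\subsection{Motivation}
\subsubsection{The Schr\"odinger and half wave equations}
The problem of unbounded Sobolev trajectories was raised by Bourgain \cite{Bourgain}. For the cubic Schr\"odinger equation on $\T^2$, arbitrarily large finite growth was obtained in \cite{CKSTT,GK}, and unbounded trajectories of the resonant system in \cite{Hani}. Hani, Pausader, Tzvetkov and Visciglia \cite{HPTV} transferred the latter to $\R\times\T^d$, $d\ge2$, by modified scattering. Xu \cite{Xu} showed in the same way that an unbounded trajectory of \eqref{Sz} produces one of \eqref{WS}; see \cite{ChenPlane} for the plane. Recently, Chen constructed infinite cascades for the half wave equation on the circle and on the line \cite{ChenT,ChenR}, and for the cubic Schr\"odinger equation on $\T^2$ \cite{ChenNLS}. In all these works the growing solutions are built for the purpose.

\subsubsection{The cubic Szeg\H{o} equation}
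Equation \eqref{Sz} was introduced by G\'erard and Grellier \cite{GG10}, who proved that it is globally well-posed in $H^s_+$, $s\ge\frac12$, and completely integrable. In \cite{GGbook} they proved that, for a dense $G_\delta$ set of smooth data, the $H^s$ norms with $s>\frac12$ are unbounded. See \cite{Poc,GP} for the equation on the line. A dense $G_\delta$ set may have measure zero, and the argument gives no way to decide whether a given datum belongs to it.

The closest work to ours is \cite{GGtori}. There G\'erard and Grellier relate irregular points of an invariant torus to small gaps between its singular values, by studying the derivative of the symbol whose Hankel operators are non-negative. They also show that the torus is bounded in a space of analytic functions when the ratios of consecutive singular values are small enough. To our knowledge, neither a criterion covering the intermediate cases nor an almost sure cascade for \eqref{Sz} was known.

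\subsection{Main results}
For $u\in H^{1/2}_+$, consider the antilinear Hilbert--Schmidt operators
$$H_uh:=\Pi_+(u\bar h),\qquad K_uh:=H_u(\e^{iy}h)$$
on $L^2_+$. Their singular values interlace, and we list them as
$$\lambda_1\ge\lambda_2\ge\lambda_3\ge\cdots,$$
with odd indices for $H_u$ and even indices for $K_u$. They are conserved by \eqref{Sz}. We call $u$ \emph{simple} if $\lambda_1>\lambda_2>\cdots>0$. We call it \emph{nonresonant} if, in addition, the numbers $\lambda_r^2$ are linearly independent over $\Q$. For a simple $u$, set
\begin{equation}\label{defs}
\delta_r:=\prod_{k\ne r}\frac{|\lambda_r-\lambda_k|}{\lambda_r+\lambda_k},\qquad
\kappa:=\limsup_{r\to\infty}\frac{\log(1/\delta_r)}{\log(1/\lambda_r)},\qquad
s_c:=\frac12+\frac1\kappa .
\end{equation}
The $\delta_r$ are the Carleson constants of the sequence $(\lambda_r)$ in the right half-plane. They are all positive if $\sum\lambda_r<\infty$. Otherwise they all vanish, and $\kappa=\infty$. Below, norms are allowed to be infinite.

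\begin{theorem}\label{Threshold}
Let $u_0\in H^{1/2}_+$ be simple, and let $u$ solve \eqref{Sz} with $u(0)=u_0$.
\begin{enumerate}
\item If $\frac12<s<s_c$, then $\sup_{t\in\R}\|u(t)\|_{H^s}<\infty$.
\item If $s>s_c$ and $u_0$ is nonresonant, then $\limsup_{t\to+\infty}\|u(t)\|_{H^s}=\infty$.
\end{enumerate}
\end{theorem}

For the gradient there is an exact formula.

\begin{theorem}\label{Gradient}
Let $u_0\in H^{1/2}_+$ be simple, and set $\Lambda:=\sum_{r\ \mathrm{even}}\lambda_r/\delta_r\in(0,\infty]$. Then $\|\partial_yu(t)\|_{L^\infty}\le\Lambda$ for every $t$. If $u_0$ is nonresonant, then
$$\limsup_{t\to+\infty}\|\partial_yu(t)\|_{L^\infty}=\Lambda .$$
\end{theorem}

\begin{remark}\label{example}
Small gaps are not needed for a cascade. We shall see that $s_c>\frac12$ forces $\lambda_r\le C\e^{-c\sqrt r}$, however regularly the singular values are spaced. The square root is sharp. If $\lambda_r=\exp(-ar^\beta)$ with $a>0$ and $0<\beta<1$, then by Lemma~\ref{Riemann}
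$$s_c=\frac12\ \text{ if }\beta<\frac12,\qquad s_c=\frac12+\frac{a^2}{\pi^2}\ \text{ if }\beta=\frac12,\qquad s_c=\infty\ \text{ if }\beta>\frac12 .$$
\end{remark}

Our next result says that the cascade is typical in the sense of measure.

\begin{theorem}\label{AS}
Let $(g_n)_{n\ge0}$ be independent standard complex Gaussian variables. Let $c_n>0$ satisfy
$$\sum_n n^{2\sigma}c_n^2<\infty\ \text{ for some }\sigma>1,\qquad \log(1/c_n)=o(\sqrt n).$$
Then $u_0=\sum_{n\ge0}c_ng_n\e^{iny}$ is almost surely nonresonant, with $s_c=\frac12$. Hence, almost surely,
$$\limsup_{t\to+\infty}\|u(t)\|_{H^s}=\infty\qquad\text{for every } s>\tfrac12 .$$
\end{theorem}

This covers $c_n=(1+n)^{-\alpha}$ for all $\alpha>\frac32$, as well as the smooth data given by $c_n=\exp(-n^\beta)$ with $0<\beta<\frac12$.

We return to the non-integrable equations. Fix an integer $N\ge13$ and a real $\varphi\in C_c^\infty(\R)$ equal to $1$ on an interval. For $u_0\in H^N_+$ and $\varepsilon>0$ small enough, Xu's modified wave operator, recalled in Section~\ref{transfer}, gives a global solution $U$ of \eqref{WS} whose asymptotic state $G_0$ is defined by
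\begin{equation}\label{G0}
\widehat G_0(\xi,y)=\varepsilon\varphi(\xi)\,\e^{iy}u_0(2y).
\end{equation}
The hat denotes the Fourier transform in $x$.

\begin{theorem}\label{Guide}
Let $u_0\in H^N_+$ be nonresonant and $\frac12<s\le N$. Then $\|U(t)\|_{L^2_xH^s_y}$ is bounded on $[0,\infty)$ if $s<s_c$, and unbounded if $s>s_c$. In particular, if $u_0$ is as in Theorem~\ref{AS} with $\sigma=N$, then almost surely $U$ is unbounded in $L^2_xH^s_y$ for every $s>\frac12$.
\end{theorem}

\begin{corollary}\label{Half}
Let $u_0\in H^\sigma_+$, $\sigma>1$, be nonresonant, and let $w_\varepsilon$ solve \eqref{HW} with datum $\varepsilon u_0$. For every $s>s_c$,
$$\lim_{\varepsilon\to0}\ \varepsilon^{-1}\sup_{t\ge0}\|w_\varepsilon(t)\|_{H^s}=\infty .$$
For the random data of Theorem~\ref{AS}, this holds almost surely for all $s>\frac12$.
\end{corollary}

\begin{remark}\mbox{}\\
\noindent{\bf 1.} The main tool is an expansion $u=\sum\lambda_n\omega_n$ in finite Blaschke products $\omega_n$, together with the exact maximum of $|\omega_n'|$ on an invariant torus. An expansion of a rational function in all-pass functions, weighted by the singular values of one Hankel operator, is due to Glover \cite{Glover}. Ours uses the two interlaced families. It comes from a recursion of Schur--Nevanlinna type, whose independence of the order of the steps is the permutability property familiar from Darboux transformations. The idea of testing a torus on its non-negative symbol is taken from \cite{GGtori}. Root exponential decay of the eigenvalues of non-negative Hankel matrices goes back to Widom \cite{Widom}.

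\noindent{\bf 2.} We do not decide the endpoint $s=s_c$, and we do not prove almost sure boundedness for Gaussian data with faster decay. Theorem~\ref{Guide} concerns asymptotic states of the form \eqref{G0}. For \eqref{HW} we only obtain unbounded amplification as $\varepsilon\to0$, and not an almost sure infinite cascade at fixed $\varepsilon$.
\end{remark}

\subsection{Organization of the paper}
Section 2 recalls the nonlinear Fourier transform of G\'erard and Grellier and contains two elementary estimates. In Section 3 we establish the expansion in Blaschke products. In Section 4 we find the exact regularity of an invariant torus. The main theorems are proved in Section 5. Section 6 collects three auxiliary lemmas.

\section{Preliminary}
\subsection{Notation}
We set $\T=\R/2\pi\mathbb Z$ and $(f|g)=\frac1{2\pi}\int_\T f\bar g\,dy$. Elements of $L^2_+$ are identified with holomorphic functions of $z$ in the unit disc, with $z=\e^{iy}$ on the boundary. The derivative in $z$ is denoted by $u'$, so that $|u'|=|\partial_yu|$ on the circle. We write $[n]=\{1,\dots,n\}$ and, for $r\le n$,
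$$\delta_{r,n}:=\prod_{k\in[n]\setminus\{r\}}\frac{|\lambda_r-\lambda_k|}{\lambda_r+\lambda_k}.$$
Thus $\delta_{r,n}$ decreases to $\delta_r$ as $n\to\infty$.

\subsection{The nonlinear Fourier transform}
Let $\lambda=(\lambda_r)_{r\ge1}\in\ell^2$ be positive and strictly decreasing. Denote by $\mathcal T(\lambda)$ the set of $u\in H^{1/2}_+$ with singular values $\lambda$. For $\psi\in\T^\infty$ and $m\ge1$, set
$$\mathscr C_m(z):=\left(\frac{\lambda_{2j-1}\e^{i\psi_{2j-1}}-z\lambda_{2k}\e^{i\psi_{2k}}}{\lambda_{2j-1}^2-\lambda_{2k}^2}\right)_{1\le j,k\le m}.$$

\begin{theorem}[\cite{GGinv,GGbook,GGtori}]\label{NLFT}
The matrix $\mathscr C_m(z)$ is invertible for $|z|\le1$. The sum $u^{(2m)}(z)$ of all the entries of its inverse is a rational function whose non-zero singular values are $\lambda_1,\dots,\lambda_{2m}$. As $m\to\infty$, it converges in $H^{1/2}$ to a function $u(\lambda,\psi)$. The map $\psi\mapsto u(\lambda,\psi)$ is a homeomorphism from $\T^\infty$ onto $\mathcal T(\lambda)\subset H^{1/2}_+$. In these coordinates, \eqref{Sz} reads $\dot\lambda_r=0$, $\dot\psi_r=\lambda_r^2$.
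\end{theorem}

\subsection{Norms}
\begin{lemma}\label{Blaschke}
Let $\omega$ be a Blaschke product of degree at most $n$, with $|\omega'|\le L$ on the circle. For $s>\frac12$,
$$\|\omega\|_{H^s}\le C_s\big(1+\sqrt n\,L^{s-\frac12}\big).$$
\end{lemma}
\begin{proof}
Write $\omega=\e^{i\Theta(y)}$. Then $\Theta'=\sum_aP_a$, where $a$ runs over the zeros of $\omega$ and $P_a=(1-|a|^2)/|\e^{iy}-a|^2$. Since $\max P_a\le L$, we have $(1-|a|)^{-1}\le L$. Hence $|\partial_y^jP_a|\le C_jL^jP_a$, and $|\partial_y^k\omega|\le C_kL^{k-1}\Theta'$ for $k\ge1$. The mean of $\Theta'$ is the degree of $\omega$, so $\|\partial_y^k\omega\|_{L^2}^2\le C_knL^{2k-1}$. The degree is also equal to $\sum_jj|\hat\omega(j)|^2$, and we conclude by interpolation.
\end{proof}

\begin{lemma}\label{count}
If $\delta_{n,n}\ge A^{-1}\lambda_n^A$ for some $A>0$ and all $n$, then $\lambda_n\le C\e^{-c\sqrt n}$ for some $c,C>0$. This applies in particular when $\kappa<\infty$.
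\end{lemma}
\begin{proof}
Suppose that the interval $(\e^{-l-1},\e^{-l}]$, $l\ge0$, contains $m\ge1$ singular values, and let $\lambda_n$ be the smallest one. Then $\delta_{n,n}\le(\frac{\e-1}{\e+1})^{m-1}$, so $m\le C(1+l)$. Summing over the intervals, at most $C(1+l)^2$ singular values exceed $\e^{-l}$.
\end{proof}

\section{Structure of the invariant tori}
We fix $\lambda$ as above and set, for $r\le n$,
\begin{equation}\label{defL}
\ell_{r,n}:=\frac{2\lambda_r}{\lambda_r+\lambda_n}\,\frac1{\delta_{r,n}},\qquad L_n:=\sum_{r\le n,\ r\text{ even}}\ell_{r,n}.
\end{equation}
The aim of this section is the following decomposition.

\begin{proposition}\label{Expansion}
For every $\psi\in\T^\infty$ there are Blaschke products $\omega_n$, $n\ge1$, of degree at most $n$, such that for all $m$
\begin{equation}\label{expansion}
u^{(2m)}=\sum_{n=1}^{2m}\lambda_n\omega_n,\qquad\text{and}\qquad \|\omega_n'\|_{L^\infty}\le L_n .
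\end{equation}
If $\psi=0$, then $\omega_n(1)=1$ and $\omega_n'(1)=L_n$. Moreover,
\begin{equation}\label{Lbounds}
\max_{r\le n}\frac1{\delta_{r,n}}\le L_n+1,\qquad L_n\le2\sum_{r\le n}\frac1{\delta_r},\qquad \sum_{n\ge1}\lambda_nL_n=\Lambda .
\end{equation}
\end{proposition}

We first rewrite the formula of Theorem~\ref{NLFT} in a form that is symmetric in all the singular values.

\subsection{An interpolation problem}
Let $I$ be a set of $n$ indices, and let $\gamma_r=\e^{i\theta_r}$, $r\in I$, be unimodular numbers. We look for polynomials $a(\mu)$, $b(\mu)$ such that
\begin{equation}\label{interp}
\begin{cases}
a\text{ is monic of degree }n,\quad a(-\mu)=(-1)^na(\mu),\\
\deg b\le n-1,\quad b(-\mu)=(-1)^{n-1}b(\mu),\\
b(\lambda_r)=\gamma_r\,a(\lambda_r)\quad\text{for all } r\in I .
\end{cases}
\end{equation}
We write $a^\#$ for the polynomial with conjugate coefficients. For distinct $\mu,\nu>0$ and $|\omega|=1$, we use the diffeomorphism of the unit circle
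$$m_{\mu,\nu,\omega}(\gamma):=\frac{\mu\gamma-\nu\omega}{\mu-\nu\bar\omega\gamma}.$$

\begin{lemma}\label{Darboux}
Problem \eqref{interp} has a unique solution, and
\begin{equation}\label{det}
aa^\#-bb^\#=\prod_{r\in I}(\mu^2-\lambda_r^2).
\end{equation}
Let $V_I$ be the coefficient of $\mu^{n-1}$ in $b$, with $V_\emptyset=0$. For $\mu>0$ different from the $\lambda_r$, $r\in I$, and $|\gamma|=1$, let
$$M_{I,\mu}(\gamma):=\frac{\gamma a(\mu)-b(\mu)}{a^\#(\mu)-\gamma b^\#(\mu)} .$$
If $k\notin I$, then $\omega:=M_{I,\lambda_k}(\gamma_k)$ has modulus one, and
\begin{equation}\label{step}
V_{I\cup\{k\}}=V_I+\lambda_k\omega,\qquad M_{I\cup\{k\},\mu}=m_{\mu,\lambda_k,\omega}\circ M_{I,\mu}.
\end{equation}
\end{lemma}

\begin{proof}
We construct a solution satisfying \eqref{det} by induction, starting from $(a,b)=(1,0)$. Let $(a,b)$ be such a solution for $I$, and let $k\notin I$. By \eqref{det}, $|a(\lambda_k)|\ne|b(\lambda_k)|$. So the numerator of $\omega$ is not zero, and the denominator is $\gamma_k$ times its conjugate. Hence $|\omega|=1$. Set
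$$\tilde a:=\mu a+\lambda_k\omega\,b^\#,\qquad \tilde b:=\mu b+\lambda_k\omega\,a^\# .$$
These polynomials have the degrees and parities required for $I\cup\{k\}$, and
$$\tilde a\tilde a^\#-\tilde b\tilde b^\#=(\mu^2-\lambda_k^2)(aa^\#-bb^\#).$$
For any unimodular $\gamma$,
\begin{align*}
\gamma\tilde a-\tilde b&=\mu(\gamma a-b)-\lambda_k\omega\,(a^\#-\gamma b^\#),\\
\tilde a^\#-\gamma\tilde b^\#&=\mu(a^\#-\gamma b^\#)-\lambda_k\bar\omega\,(\gamma a-b).
\end{align*}
The first expression vanishes at $(\mu,\gamma)=(\lambda_k,\gamma_k)$ by the choice of $\omega$. It also vanishes at $(\lambda_r,\gamma_r)$ for $r\in I$, because both $\gamma a-b$ and $a^\#-\gamma b^\#$ vanish there. Thus $(\tilde a,\tilde b)$ solves \eqref{interp} for $I\cup\{k\}$, and the same formulas give \eqref{step}.

For uniqueness, note that $a$ and $b$ are coprime. Indeed, by \eqref{det} a common zero would be real, and it would then be a double zero of the right hand side of \eqref{det}. If $(a_1,b_1)$ is another solution, then $ab_1-ba_1$ is odd, has degree at most $2n-1$, and vanishes at the $2n$ points $\pm\lambda_r$. It is therefore zero. So $a$ divides $a_1$, and $(a_1,b_1)=(a,b)$.
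\end{proof}

By uniqueness, $V_I$ and $M_{I,\mu}$ do not depend on the order in which the indices are added. We shall use this freedom repeatedly. Uniqueness also gives
\begin{equation}\label{homog}
V_I(\e^{i\phi}\gamma)=\e^{i\phi}V_I(\gamma),\qquad\phi\in\R .
\end{equation}

\begin{lemma}\label{link}
Let $|z|=1$, and set
\begin{equation}\label{gamma}
\gamma_r=\e^{-i\psi_r}\ \text{ for odd } r,\qquad \gamma_r=\bar z\,\e^{-i\psi_r}\ \text{ for even } r.
\end{equation}
Then $u^{(2m)}(z)=V_{[2m]}$.
\end{lemma}
\begin{proof}
Let $X\in\C^m$ solve $\mathscr C_m(z)X=(1,\dots,1)^T$, so that $u^{(2m)}(z)=\sum_k X_k$. With $Q=\prod_{k\le m}(\mu^2-\lambda_{2k}^2)$, define
$$a=Q\Big(1+\sum_{k=1}^m\frac{\lambda_{2k}\bar\gamma_{2k}X_k}{\mu^2-\lambda_{2k}^2}\Big),\qquad b=Q\sum_{k=1}^m\frac{\mu X_k}{\mu^2-\lambda_{2k}^2}.$$
The identity $b(\lambda_r)=\gamma_ra(\lambda_r)$ holds by inspection for even $r$. For $r=2j-1$ it is the $j$-th equation of the linear system. So $(a,b)$ solves \eqref{interp} for $I=[2m]$, and the coefficient of $\mu^{2m-1}$ in $b$ is $\sum_k X_k$.
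\end{proof}

\subsection{Dependence on the angles}
With $\zeta=\bar\omega\gamma$, we have $\arg m_{\mu,\nu,\omega}(\gamma)=\arg\gamma-2\arg(\mu-\nu\zeta)$. Therefore
\begin{equation}\label{dm}
\frac{\partial\arg m}{\partial\arg\gamma}=P:=\frac{\mu^2-\nu^2}{|\mu-\nu\zeta|^2},\qquad
\frac{\partial\arg m}{\partial\arg\omega}=1-P,\qquad
\Big|\frac{\partial\arg m}{\partial\mu}\Big|\le\frac{2\nu}{(\mu-\nu)^2}.
\end{equation}
The quantity $P$ has the sign of $\mu-\nu$, and
\begin{equation}\label{P}
\frac{|\mu-\nu|}{\mu+\nu}\le|P|\le\frac{\mu+\nu}{|\mu-\nu|}.
\end{equation}
The upper bound is attained at $\zeta=1$ and the lower bound at $\zeta=-1$.

By \eqref{step}, $M_{I,\mu}$ is a composition of maps $m_{\mu,\lambda_k,\omega}$, one for each $k\in I$, in which the parameters $\omega$ depend only on the data indexed by $I$. The map $m_{\mu,\nu,1}$ fixes $1$ and $-1$. So if $\gamma_k=1$ for all $k\in I$, all these parameters are equal to $1$. We set
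$$\omega_n:=M_{[n-1],\lambda_n}(\gamma_n),\qquad\text{so that}\qquad V_{[n]}=\sum_{k\le n}\lambda_k\omega_k .$$

\begin{lemma}\label{angles}
Let $r\le n$.
\begin{enumerate}
\item As $\theta_r$ varies, $V_{[n]}$ stays on a circle of radius $\lambda_r$, and
$$|\partial_{\theta_r}V_{[n]}|\le\lambda_r/\delta_{r,n}.$$
If all the $\gamma_k$ are equal to $1$, then $\partial_{\theta_r}V_{[n]}=i(-1)^{r-1}\lambda_r/\delta_{r,n}$. If $\gamma_r=-1$ and the other $\gamma_k$ are equal to $1$, then $|\partial_{\theta_r}V_{[n]}|\le\lambda_r$.
\item We have
$$0<(-1)^{r-1}\partial_{\theta_r}\arg\omega_n\le\ell_{r,n},$$
with equality on the right if all the $\gamma_k$ are equal to $1$. The winding number of $\omega_n$ in the variable $\theta_r$ has modulus at most $2$.
\end{enumerate}
\end{lemma}

\begin{proof}
We add the index $r$ last. This gives
\begin{equation}\label{last}
V_{[n]}=V_{[n]\setminus\{r\}}+\lambda_r\,M_{[n]\setminus\{r\},\lambda_r}(\gamma_r),
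\end{equation}
where the first term and the map $M$ do not depend on $\gamma_r$. The derivative of $\arg M$ in $\theta_r$ is a product of $n-1$ factors $P$, of which exactly $r-1$ are negative. By \eqref{P}, this proves (1), and also (2) for $r=n$.

Now let $r<n$ and $J=[n-1]\setminus\{r\}$. Adding $r$ after the indices of $J$, we get
$$\omega_n=m_{\lambda_n,\lambda_r,\beta}(\alpha),\qquad \alpha=M_{J,\lambda_n}(\gamma_n),\quad \beta=M_{J,\lambda_r}(\gamma_r).$$
Only $\beta$ depends on $\theta_r$. The map $\gamma_r\mapsto\beta$ is a diffeomorphism of the circle, and
$$0<(-1)^{r-1}\partial_{\theta_r}\arg\beta\le1/\delta_{r,n-1}.$$
Since $\lambda_n<\lambda_r$, the derivative of $\arg\omega_n$ in $\arg\beta$ is $1-P$ with $P<0$. Its mean is $2$, which gives the winding number. It is at most
$$1+\frac{\lambda_r+\lambda_n}{\lambda_r-\lambda_n}=\frac{2\lambda_r}{\lambda_r-\lambda_n}.$$
The product of the two upper bounds is $\ell_{r,n}$, and both are attained when all the $\gamma_k$ are equal to $1$.
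\end{proof}

\subsection{Proof of Proposition~\ref{Expansion}}
Take $\gamma$ as in \eqref{gamma}. Then $u^{(n)}:=V_{[n]}$ and $\omega_n$ are functions of $z=\e^{iy}$, and Lemma~\ref{link} gives the expansion in \eqref{expansion} on the circle.

For even $n$, $u^{(n)}$ belongs to the disc algebra by Theorem~\ref{NLFT}. For odd $n$, we have $|u^{(n+1)}-u^{(n)}|=\lambda_{n+1}$ on the circle, and $u^{(n)}$ does not depend on $\lambda_{n+1}$. Letting $\lambda_{n+1}\to0$, we see that $u^{(n)}$ belongs to the disc algebra too. Hence $\omega_n=(u^{(n)}-u^{(n-1)})/\lambda_n$ is in the disc algebra and is unimodular on the circle. It is therefore a finite Blaschke product.

By \eqref{gamma}, the derivative $\partial_y$ acts as $-\sum_{r\text{ even}}\partial_{\theta_r}$. Lemma~\ref{angles}(2) then shows that the degree of $\omega_n$ is at most $2\lfloor n/2\rfloor$, and that $|\omega_n'|\le L_n$ on the circle. If $\psi=0$ and $z=1$, all the $\gamma_k$ are equal to $1$, so $\omega_n(1)=1$ and $\omega_n'(1)=L_n$.

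It remains to prove \eqref{Lbounds}. By \eqref{homog}, $\sum_{r\le n}\partial_{\theta_r}\arg\omega_n=1$. At the point where all the $\gamma_k$ are equal to $1$, this reads
$$\sum_{r\le n,\ r\text{ odd}}\ell_{r,n}=L_n+1.$$
Since $\delta_{r,n}^{-1}\le\ell_{r,n}\le2\delta_r^{-1}$, the two inequalities in \eqref{Lbounds} follow. Finally, for $\psi=0$, Lemma~\ref{angles}(1) gives
$$\sum_{k\le n}\lambda_kL_k=(u^{(n)})'(1)=\sum_{r\le n,\ r\text{ even}}\frac{\lambda_r}{\delta_{r,n}},$$
and the right hand side increases to $\Lambda$. \qed

\section{The resonant system}
In this section we determine the Sobolev spaces in which $\mathcal T(\lambda)$ is bounded. The numbers $\kappa$, $s_c$ and $\Lambda$ are those of the sequence $\lambda$.

\subsection{Bounded tori}
\begin{proposition}\label{upper}
If $\frac12<s<s_c$, then $\mathcal T(\lambda)$ is bounded in $H^s$.
\end{proposition}
\begin{proof}
Choose $\kappa'>\kappa$ with $\kappa'(s-\frac12)<1$. Then $\delta_r^{-1}\le C\lambda_r^{-\kappa'}$ for all $r$, so $L_n\le Cn\lambda_n^{-\kappa'}$ by \eqref{Lbounds}. By Proposition~\ref{Expansion} and Lemma~\ref{Blaschke},
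$$\|u^{(2m)}\|_{H^s}\le C\sum_{n\ge1}n^{s}\lambda_n^{1-\kappa'(s-\frac12)},$$
uniformly in $m$ and $\psi$. The series converges by Lemma~\ref{count}.
\end{proof}

\subsection{The non-negative symbol}
Let $u_*:=u(\lambda,0)$. In this subsection, $\omega_n$ denotes the Blaschke products associated with $\psi=0$.

\begin{lemma}\label{positive}
Assume that $u_*\in H^s$ for some $s>\frac12$. Then $\sum\lambda_r<\infty$, and for $|z|\le1$,
\begin{equation}\label{nocancel}
\re\big(u_*(1)-u_*(z)\big)=\sum_{n\ge1}\lambda_n\big(1-\re\omega_n(z)\big),
\end{equation}
where all the terms are non-negative. Moreover, $\Lambda\le\|u_*'\|_{L^\infty}$.
\end{lemma}
\begin{proof}
The rational function $v=u_*^{(2m)}$ has real Taylor coefficients. The real symmetric matrices $(\hat v(j+k))_{j,k\ge0}$ and $(\hat v(j+k+1))_{j,k\ge0}$ have finite rank, and their traces add up to
$$v(1)=\lambda_1+\dots+\lambda_{2m}.$$
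This is also the sum of their singular values, so both matrices are non-negative. Letting $m\to\infty$, the same holds for the two matrices of $u_*$. Taking their traces, we get $\sum\lambda_r=\sum_j\hat u_*(j)$, which is finite since $s>\frac12$.

The series $u_*=\sum\lambda_n\omega_n$ therefore converges uniformly on the closed disc, and \eqref{nocancel} follows. Take $z=x\in(0,1)$ in \eqref{nocancel}, keep finitely many terms, divide by $1-x$ and let $x\to1$. This gives $\sum\lambda_nL_n\le\|u_*'\|_{L^\infty}$.
\end{proof}

\begin{corollary}\label{lip}
We have $\sup_{u\in\mathcal T(\lambda)}\|u'\|_{L^\infty}=\Lambda$.
\end{corollary}
\begin{proof}
Proposition~\ref{Expansion} gives $\|u'\|_{L^\infty}\le\Lambda$ on $\mathcal T(\lambda)$. Conversely, if $u_*'$ is bounded, then $u_*\in H^1$ and Lemma~\ref{positive} applies.
\end{proof}

\subsection{Unbounded tori}
\begin{proposition}\label{lower}
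If $s>\frac12$ and $\mathcal T(\lambda)$ is bounded in $H^s$, then $s\le s_c$.
\end{proposition}
\begin{proof}
Let $\alpha=s-\frac12$. We have to prove that $\kappa\le1/\alpha$.

\medskip
\noindent{\bf 1. The case $\alpha\le1$.} Let $0<\beta<\alpha$. Since $\sum_j j^\beta|\hat u_*(j)|<\infty$, we have
$$|u_*(1)-u_*(z)|\le C|1-z|^\beta,\qquad|z|\le1 .$$
For $n\ge2$, summing over the zeros $a$ of $\omega_n$,
$$L_n=\omega_n'(1)=\sum_a\frac{1-|a|^2}{|1-a|^2}\le\sum_a\frac2{|1-a|}.$$
Hence some zero satisfies $|1-a|\le2n/L_n$. Taking $z=a$ in \eqref{nocancel}, we get $\lambda_n\le C(n/L_n)^\beta$. By \eqref{Lbounds}, it follows that
\begin{equation}\label{finite}
\delta_{r,n}^{-1}\le C\,n\,\lambda_n^{-1/\beta}\qquad\text{for all } r\le n.
\end{equation}
Since $n\lambda_n\le\sum\lambda_r<\infty$, Lemma~\ref{count} applies, and $\lambda_n\le C\e^{-c\sqrt n}$.

Fix $\eta>0$. For $r$ large, let $n\ge r$ be the last index such that $\lambda_n\ge\lambda_r^{1+\eta}$. Then $n\le C\log^2(1/\lambda_r)$. For $k>n$ we have $\lambda_k\le\lambda_r/2$, and
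$$\sum_{k>n}\lambda_k\le\lambda_{n+1}^{\frac1{1+\eta}}\sum_{k\ge1}\lambda_k^{\frac\eta{1+\eta}}\le C\lambda_r .$$
Therefore
$$\frac{\delta_r}{\delta_{r,n}}=\prod_{k>n}\frac{1-\lambda_k/\lambda_r}{1+\lambda_k/\lambda_r}\ge\exp\Big(-3\sum_{k>n}\frac{\lambda_k}{\lambda_r}\Big)\ge c>0 .$$
With \eqref{finite}, this gives $\delta_r^{-1}\le C\log^2(1/\lambda_r)\,\lambda_r^{-(1+\eta)/\beta}$. Letting $\eta\to0$ and $\beta\to\alpha$, we obtain $\kappa\le1/\alpha$.

\medskip
\noindent{\bf 2. The case $\alpha>1$.} Now $u_*'$ is bounded, so $\sum\lambda_nL_n=\Lambda<\infty$ by Lemma~\ref{positive}. Hence, for every $\psi$, the series $\sum\lambda_n\omega_n$ converges in $C^1$.

Fix $r$. Let $\tilde u\in\mathcal T(\lambda)$ be the point with $\psi_r=\pi$ and all other angles equal to zero. Set $f=u_*-\tilde u$, and $f_n=u_*^{(n)}-\tilde u^{(n)}$ for $n\ge r$. By Lemma~\ref{angles}(1),
$$\|f_n\|_{L^\infty}\le2\lambda_r.$$
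If $r$ is even, the same lemma gives
$$(u_*^{(n)})'(1)=\sum_{k\le n,\ k\text{ even}}\frac{\lambda_k}{\delta_{k,n}},\qquad
|(\tilde u^{(n)})'(1)|\le\lambda_r+\sum_{k\le n,\ k\text{ even},\ k\ne r}\frac{\lambda_k}{\delta_{k,n}} .$$
Thus $|f_n'(1)|\ge\lambda_r(\delta_{r,n}^{-1}-1)$.

If $r$ is odd, we consider $zu^{(n)}$ instead. By \eqref{homog}, it is the value of $V_{[n]}$ at the point $(z\gamma_k)$, where only the odd coordinates depend on $z$. The same computation, with sums over odd $k$, gives $|(zf_n)'(1)|\ge\lambda_r(\delta_{r,n}^{-1}-1)$. In both cases, letting $n\to\infty$,
$$\|f\|_{L^\infty}\le2\lambda_r,\qquad |f'(1)|\ge\lambda_r(\delta_r^{-1}-3).$$

On the other hand, $\|f\|_{H^s}$ is bounded independently of $r$. Cutting smoothly at a frequency $R\ge1$ and using Bernstein's inequality,
$$\|f'\|_{L^\infty}\le CR\|f\|_{L^\infty}+CR^{1-\alpha}\|f\|_{H^s}.$$
For $r$ large we take $R=\lambda_r^{-1/\alpha}$, and we get $\delta_r^{-1}\le C\lambda_r^{-1/\alpha}$. Hence $\kappa\le1/\alpha$.
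\end{proof}

\section{The main results}
\subsection{Bounded and unbounded trajectories}
\begin{proof}[Proof of Theorems~\ref{Threshold} and \ref{Gradient}]
The trajectory lies in $\mathcal T(\lambda)$, so the upper bounds follow from Proposition~\ref{upper} and Corollary~\ref{lip}.

Assume that $u_0$ is nonresonant. By Kronecker's theorem, for every $T$ the set $\{(\psi_r+t\lambda_r^2)_{r\ge1}:t\ge T\}$ is dense in $\T^\infty$. By Theorem~\ref{NLFT}, the set $\{u(t):t\ge T\}$ is then dense in $\mathcal T(\lambda)$ for the $H^{1/2}$ topology. The functions $v\mapsto\|v\|_{H^s}$ and $v\mapsto\|v'\|_{L^\infty}$ are lower semicontinuous for this topology. So the upper limit of each of them along the trajectory equals its supremum on $\mathcal T(\lambda)$. We conclude by Proposition~\ref{lower} and Corollary~\ref{lip}.
\end{proof}

\subsection{Random data}
\begin{proof}[Proof of Theorem~\ref{AS}]
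Almost surely $u_0\in H^\sigma_+$ with $\sigma>1$. So $H_{u_0}$ and $K_{u_0}$ are of trace class \cite{Peller}, that is, $\sum\lambda_r<\infty$.

We regard $H_u$ and $K_u$ as real linear operators. They are self-adjoint for the inner product $\re(\cdot|\cdot)$, because
\begin{equation}\label{sym}
(H_uh|h')=(u|hh'),\qquad (K_uh|h')=(u|zhh').
\end{equation}
Their positive eigenvalues, counted with multiplicity, are the positive singular values, and their norms are at most $\|u\|_{L^\infty}$. We denote by $\mathcal V$ the set of the directions $z^n$ and $iz^n$, $n\ge0$.

\medskip
\noindent{\bf Step 1: The singular values decay slowly.}
Let $D_m=\det(\hat u_0(j+k))_{0\le j,k<m}$ and $D_0=1$. We have
$$D_m=c_{2m-2}\,g_{2m-2}\,D_{m-1}+R_m,$$
where $D_{m-1}$ and $R_m$ depend only on $g_0,\dots,g_{2m-3}$. By induction, $D_m\ne0$ almost surely, and
$$\mathbb P\big(|D_m|\le m^{-1}c_{2m-2}|D_{m-1}|\big)\le m^{-2}.$$
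By the Borel--Cantelli lemma, almost surely $|D_m/D_{m-1}|\ge c_{2m-2}/m$ for all large $m$. Since $|D_m|\le\lambda_1\lambda_3\cdots\lambda_{2m-1}$, all the singular values are positive, and
\begin{equation}\label{slow}
\sum_{j\le m}\log\frac1{\lambda_{2j-1}}\le C+\sum_{j\le m}\log\frac{j}{c_{2j-2}}=o(m^{3/2}).
\end{equation}

\medskip
\noindent{\bf Step 2: The datum is simple.}
Let $\rho_j=\lambda_{2j-1}$ and $\rho_0=\infty$. For $j\ge1$ and $m\ge2$, let $Z$ be the set of $u\in H^\sigma_+$ such that
$$\rho_{j-1}>\rho_j=\dots=\rho_{j+m-1}>\rho_{j+m}.$$
For $u\in Z$, let $E$ be the real eigenspace $\ker(H_u-\rho_j)$. For $v\in\mathcal V$, let $Z_v$ be the set of $u\in Z$ for which the compression of $H_v$ to $E$ is not a multiple of the identity. This set is open in $Z$.

The sets $Z_v$ cover $Z$. Indeed, if $e_1,e_2\in E$ are orthonormal, then $e_1e_2$ is a non-zero holomorphic function with boundary values in $L^1$. So $\re(v|e_1e_2)\ne0$ for some $v\in\mathcal V$, and $u\in Z_v$ by \eqref{sym}. If $u\in Z_v$, the $m$ eigenvalues of $H_{u+\tau v}$ near $\rho_j$ are $\rho_j+\tau\nu_i+o(\tau)$, where the $\nu_i$ are the eigenvalues of the compression. These are not all equal, so $u+\tau v\notin Z$ for small real $\tau\ne0$. By Lemma~\ref{null}, $\mathbb P(u_0\in Z)=0$.

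Thus the singular values of $H_{u_0}$ are almost surely distinct. The same holds for $K_{u_0}$, which is the operator $H$ associated with $\sum_n c_{n+1}g_{n+1}z^n$. By Lemma~\ref{common}, $u_0$ is almost surely simple. By Lemma~\ref{count}, $\kappa<\infty$ would contradict \eqref{slow}. Hence $s_c=\frac12$ almost surely.

\medskip
\noindent{\bf Step 3: The datum is nonresonant.}
Fix integers $k_1,\dots,k_n$, not all zero, and set $F(u)=\sum_{r\le n}k_r\lambda_r(u)^2$. Let $u=u(\lambda,\psi)\in H^\sigma_+$ be simple. By \eqref{sym} and perturbation theory for simple eigenvalues, for bounded $h\in H^{1/2}_+$,
\begin{equation}\label{dF}
F(u+h)=F(u)+\re(h|\Phi)+O(\|h\|_{L^\infty}^2),
\end{equation}
where
$$\Phi=2\sum_{r\le n,\ r\text{ odd}}k_r\lambda_re_r^2+2z\sum_{r\le n,\ r\text{ even}}k_r\lambda_re_r^2 .$$
Here $e_r$ is a unit eigenvector for the eigenvalue $\lambda_r$, of $H_u$ if $r$ is odd and of $K_u$ if $r$ is even.

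We claim that $\Phi\ne0$. Choose $r$ with $k_r\ne0$. Let $u_\tau$ be obtained from $u(\lambda,\psi)$ by replacing $\lambda_r$ with $\lambda_r+\tau$, for $\tau$ small. By \eqref{dm} and \eqref{P}, for $\mu$ near $\lambda_r$ and every $l\ge r$,
$$\big|\partial_\mu M_{[l]\setminus\{r\},\mu}(\gamma)\big|\le\prod_{k\ne r}\frac{\mu+\lambda_k}{|\mu-\lambda_k|}\ \sum_{k\ne r}\frac{2\lambda_k}{(\mu-\lambda_k)^2}.$$
The right hand side is bounded, since $\sum\lambda_k<\infty$. By \eqref{last}, it follows that $\|u_\tau-u\|_{L^\infty}\le C|\tau|$. But $F(u_\tau)-F(u)=2k_r\lambda_r\tau+k_r\tau^2$. In view of \eqref{dF}, this proves the claim.

Let $Z$ be the set of simple $u\in H^\sigma_+$ with $F(u)=0$. For $v\in\mathcal V$, let $Z_v$ be the open subset of $Z$ where $\re(v|\Phi)\ne0$. These sets cover $Z$, by the claim. If $u\in Z_v$, then $F(u+\tau v)\ne0$ for small real $\tau\ne0$, by \eqref{dF}. Lemma~\ref{null} gives $\mathbb P(u_0\in Z)=0$. There are countably many choices of $(k_1,\dots,k_n)$, so $u_0$ is almost surely nonresonant. The last assertion of the theorem now follows from Theorem~\ref{Threshold}.
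\end{proof}

\subsection{The wave guide and half wave equations}\label{transfer}
We use the following case of Xu's theorem. Her norms are
\begin{gather*}
\|F\|_S=\|F\|_{H^N_{x,y}}+\|xF\|_{L^2_{x,y}},\\
\|F\|_{S^+}=\|F\|_S+\|(1-\partial_{xx})^4F\|_S+\|xF\|_S.
\end{gather*}

\begin{theorem}[{\cite[Theorem 1.4]{Xu}}]\label{XuThm}
Let $N\ge13$. Assume that $G_0$ has only odd positive Fourier modes in $y$, and that $\|G_0\|_{S^+}$ is small enough. Let $\widehat G(\cdot,\xi,\cdot)$ solve \eqref{Sz} with datum $\widehat G_0(\xi,\cdot)$, for each $\xi$. Then \eqref{WS} has a solution $U\in C([0,\infty);S)$ such that
$$\|U(t)-\e^{it\mathcal A}G(\pi\ln t)\|_S\to0\quad\text{as }t\to+\infty.$$
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{Guide}]
The function $G_0$ in \eqref{G0} satisfies these assumptions for $\varepsilon$ small. If $u$ solves \eqref{Sz}, then so does $\e^{iy}u(t,2y)$. Hence
$$\widehat G(\tau,\xi,y)=\varepsilon\varphi(\xi)\,\e^{iy}\,u\big(\varepsilon^2\varphi(\xi)^2\tau,2y\big).$$
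Since $\varphi$ has compact support and is equal to $1$ on an interval, for $\tau\ge0$,
$$c\,\varepsilon\,\|u(\varepsilon^2\tau)\|_{H^s}\le\|G(\tau)\|_{L^2_xH^s_y}\le C\varepsilon\,\sup_{t\ge0}\|u(t)\|_{H^s}.$$
The group $\e^{it\mathcal A}$ preserves the norm of $L^2_xH^s_y$, and the $S$ norm controls this norm for $s\le N$. The result follows from Theorems~\ref{XuThm}, \ref{Threshold} and \ref{AS}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{Half}]
G\'erard and Grellier proved in \cite{GGhalf} that, for every $\eta>0$, there is $c>0$ such that
$$\|w_\varepsilon(t,\cdot)-\varepsilon u(\varepsilon^2t,\cdot-t)\|_{H^\sigma}=O(\varepsilon^{3-\eta})\qquad\text{for }0\le t\le c\,\varepsilon^{-2}\log(1/\varepsilon).$$
For fixed $\tau\ge0$, a translate of $\varepsilon^{-1}w_\varepsilon(\tau/\varepsilon^2)$ therefore converges to $u(\tau)$ in $H^\sigma$. By lower semicontinuity,
$$\liminf_{\varepsilon\to0}\ \varepsilon^{-1}\sup_{t\ge0}\|w_\varepsilon(t)\|_{H^s}\ge\|u(\tau)\|_{H^s}.$$
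We take the supremum over $\tau$ and apply Theorems~\ref{Threshold} and \ref{AS}.
\end{proof}

\section{Appendix}
\begin{lemma}\label{null}
Let $u_0$ be as in Theorem~\ref{AS}. Let $Z=\bigcup_{v\in\mathcal V}Z_v$, where the $Z_v$ are Borel subsets of $H^\sigma_+$. Assume that for each $u\in Z_v$ we have $u+\tau v\notin Z$ for all small enough real $\tau\ne0$. Then $\mathbb P(u_0\in Z)=0$.
\end{lemma}
\begin{proof}
The intersection of $Z_v$ with a real line of direction $v$ consists of isolated points, so it is countable. The coordinate of $u_0$ along $v$ has a density and is independent of the other coordinates. By Fubini's theorem, $\mathbb P(u_0\in Z_v)=0$. Finally, $\mathcal V$ is countable.
\end{proof}

The next fact is contained in the spectral theory of \cite{GGbook}. We include its short proof.

\begin{lemma}\label{common}
A number $\rho>0$ cannot be a singular value of multiplicity one for both $H_u$ and $K_u$.
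\end{lemma}
\begin{proof}
Suppose that $\ker(H_u^2-\rho^2)=\C e$ and $\ker(K_u^2-\rho^2)=\C f$, with $H_ue=\rho e$. Recall that $K_u^2=H_u^2-(\cdot|u)u$, and that $K_u=S^*H_u=H_uS$, where $S$ is the multiplication by $z$. Computing $(K_u^2f|e)$ in two ways, we get $(f|u)(u|e)=0$. Whichever factor vanishes, $e$ and $f$ are collinear and $(u|e)=0$.

Since $(u|e)=(H_ue|1)=\rho\,e(0)$, we can write $e=zg$ with $g\in L^2_+$. Then $K_ug=\rho e$ and $K_ue=\rho g$, so $g\in\C f=\C e$. This is impossible, because $zg$ is not a multiple of $g$.
\end{proof}

\begin{lemma}\label{Riemann}
If $\lambda_r=\exp(-ar^\beta)$ with $a>0$ and $0<\beta<1$, then
$$\log\frac1{\delta_r}\sim\frac{\pi^2}{2a\beta}\,r^{1-\beta}\qquad\text{as }r\to\infty .$$
\end{lemma}
\begin{proof}
Let $\chi(x)=\log\coth(|x|/2)$. This function is decreasing in $|x|$, it decays exponentially, and $\int_\R\chi=\pi^2/2$. We have
$$\log(1/\delta_r)=\sum_{k\ne r}\chi(ak^\beta-ar^\beta).$$
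The indices with $|k-r|>r^{1-\beta/2}$ contribute $o(1)$. For the others,
$$ak^\beta-ar^\beta=(1+o(1))\,a\beta r^{\beta-1}(k-r)$$
uniformly. By monotonicity, the sum is then bounded above and below by Riemann sums for $\chi$ with step $(1+o(1))a\beta r^{\beta-1}$, and the result follows.
\end{proof}

\end{document}
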